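# Beating factor 2 for directed diameter: the exponent is 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diameter of a directed graph with $m$ edges can be 2-approximated in near-linear time. We determine the cost of doing better. We give a combinatorial $(2-\varepsilon)$-approximation in time $\tilde O(m^{4/3+O(\varepsilon)})$. Under the All-Nodes $k$-Cycle hypothesis, we show that every fixed ratio below 2 requires time $m^{4/3-o(1)}$, even in unweighted graphs and with constant additive error. This separates directed from undirected graphs, where the exponent tends to 1. We also give the first truly subquadratic $(2+\varepsilon)$-approximation for min-diameter, and a truly subquadratic 3-approximation for directed 2-mode diameter.

## 1. Introduction

Unless stated otherwise, graphs are directed, with $m$ edges and nonnegative integer weights bounded by $\mathrm{poly}(m)$. An $\alpha$-approximation of $D$ is a value in $[D/\alpha,D]$. Our algorithms are randomized and succeed with high probability (w.h.p.). We study three parameters:

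- The *diameter* is $\max_{s,t}d(s,t)$.
- The *min-diameter* is $\max_{s,t}\min\{d(s,t),d(t,s)\}$.
- The *2-mode diameter* of a red and a blue graph on the same vertices is $\max_{s,t}\min\{d_{\rm red}(s,t),d_{\rm blue}(s,t)\}$. It was introduced by Kirkpatrick and Vassilevska Williams [KV25] and generalizes the other two.

### Previous results

**Diameter.** Factor 2 takes $\tilde O(m)$ time, and factor $3/2$ takes $\tilde O(m^{3/2})$ time [RV13, CLRSTV14]. In *undirected* unweighted graphs, Cairo, Grossi and Rizzi [CGR16] achieve factor $2-2^{-j}$, up to constant additive error, in time $\tilde O(m^{1+1/(j+1)})$. This scheme was recently derandomized [KRQV26].

Whether directed graphs are truly harder was asked in [RV19]. Abboud, Dalirrooyfard, Li and Vassilevska Williams [ADLV23] call it the main open question on directed diameter algorithms. Using fast matrix multiplication, they obtain factor $7/4$ in time $O(m^{1.458})$. As their ratio tends to 2, their exponent decreases to $1+2/(7-\omega)\approx1.432$. They ask whether a combinatorial algorithm can beat $m^{3/2}$.

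Reductions from $j$-Orthogonal Vectors give a conditional lower bound of $m^{1+1/(j-1)-o(1)}$ for ratios below $2-1/j$ [RV13, Bon21, DW21, Li21, DLV21]. This exponent tends to 1. The bound was conjectured to be tight, including for directed graphs (see [Bon21, Conjecture 2]).

**Min-diameter.** A ratio below 2 in time $O(m^{2-\delta})$ would refute the Orthogonal Vectors (OV) hypothesis [AVW16, BKV23]. The best ratio known in such time is 3. It was first achieved in time $\tilde O(m\sqrt n)$ on $n$ vertices [DVVWXY19]. Kirkpatrick [Kir26] achieved it in near-linear time, improving on the factor 4 of [CZ22].

**Directed 2-mode diameter.** Finiteness can be decided in near-linear time [KV25]. That paper asks whether a constant ratio is possible "in linear or even subquadratic time."

### New results

**Theorem 1.** For every integer $2\le r\le m^{1/3}$, the diameter can be $(2-\frac1{2r})$-approximated in time
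$$\tilde O\big(m^{\frac43+\frac1{9r-3}}\big).$$

The algorithm uses no matrix multiplication. For $r=2$ it gives factor $7/4$ in time $\tilde O(m^{7/5})$. This beats the entire tradeoff of [ADLV23], even if $\omega=2$. For $r=\lceil\log m\rceil$ it gives factor $2-\Omega(1/\log m)$ in time $\tilde O(m^{4/3})$.

In *All-Nodes $k$-Cycle*, the input is a digraph with parts $V_1,\dots,V_k$, whose edges go from each part to the next one cyclically. The question is whether every vertex of $V_1$ lies on a $k$-cycle. Let $N$ be the number of vertices plus edges.

**Hypothesis [ADLV23].** For every $\delta>0$ there is a $k$ such that All-Nodes $k$-Cycle has no $O(N^{2-\delta})$-time algorithm. We take this to include randomized algorithms.

**Theorem 2.** For every integer $L\ge1$, an All-Nodes $k$-Cycle instance can be transformed deterministically, in time $O(L^3N^{3/2})$, into an unweighted digraph of size $O(L^3N^{3/2})$. Its diameter is at most $2L+k+2$ for a yes-instance, and at least $4L-1$ for a no-instance.

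Suppose an $O(m^c)$-time algorithm, $c\ge1$, returns a value in $[D/(2-\varepsilon)-\beta,\,D]$, for constants $\varepsilon\in(0,1)$ and $\beta\ge0$. Taking $L$ to be a sufficiently large constant, it solves All-Nodes $k$-Cycle in time $O(N^{3c/2})$ for every $k$. Together with Theorem 1, this gives our main result.

**Main Corollary.** Let $\theta$ be the infimum of the $c$ for which some fixed ratio below 2 can be achieved for directed diameter in time $O(m^c)$. Then $\theta\le4/3$. Under the All-Nodes $k$-Cycle hypothesis, $\theta=4/3$. This holds for weighted and unweighted graphs, with or without constant additive error.

Under the hypothesis, then, directed diameter is strictly harder than undirected diameter, and the conjectured tradeoff fails for directed graphs.

**Theorem 3.** For $0<\varepsilon\le1$, the min-diameter can be $(2+\varepsilon)$-approximated in time $\tilde O(m^{3/2}/\varepsilon)$.

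Thus, under the OV hypothesis, the approximation threshold for min-diameter in truly subquadratic time is exactly 2.

**Theorem 4.** Directed 2-mode diameter can be 3-approximated in time $\tilde O(m^{7/4})$. Under the All-Nodes $k$-Cycle hypothesis, every fixed ratio below 3 requires time $m^{4/3-o(1)}$.

This answers the subquadratic part of the question of [KV25].

### Scope and sources of ideas

Several fine-grained hypotheses were refuted in 2026, including 3SUM and APSP [AV26]. To our knowledge, All-Nodes $k$-Cycle is not among them. Theorem 2 itself is unconditional: a directed analogue of [CGR16] would solve All-Nodes $k$-Cycle in time $O(N^{3/2+\delta})$ for all $k$ and all $\delta>0$. Nothing here assumes SETH. We do not determine the exact exponent for each individual ratio in $[5/3,2)$.

Theorem 1 combines three earlier ideas:

- complementary covering sets, as in Li's nondeterministic algorithms [Li21];
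- intersecting balls between two covering sets [ADLV23];
- making clusters small [TZ01], used for diameter in [BRSVW18, KRQV26].

Theorem 3 adapts pruned searches from girth approximation [CLRS20, DV20]. Theorem 4 adapts the two-type classification of [Kir26], whose current version treats min-diameter only.

## 2. Preliminaries

**Bounded degree.** We may assume there are no isolated vertices. Replace each vertex by a directed zero-weight cycle with one node per incident edge. In a 2-mode graph, put this cycle in both colors. All three parameters are preserved. So our algorithms assume $n=O(m)$ vertices, with in-degree and out-degree at most 2 in each color.

**Testers.** Let $D$ be the parameter to be approximated, and let $\alpha\le3$. An *$\alpha$-tester* takes a threshold $K>0$. It accepts w.h.p. if $D\le K$, and never accepts if $D>\alpha K$. It suffices to bound its running time w.h.p. when $D\le K$, since it can reject on exceeding that bound.

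A tester gives an $\alpha$-approximation with $O(\log m)$ calls. If it rejects a threshold exceeding all finite distances, then $D=\infty$. Otherwise, binary search finds an accepted integer $K\ge0$ such that $K-1$ is rejected or negative. Threshold 0 is simulated by threshold $1/4$. Then $K\le D\le\alpha K$. Inside a tester, we rescale the weights to make $K$ convenient.

Write $B^+(v,\rho)=\{x:d(v,x)\le\rho\}$ and $B^-(v,\rho)=\{x:d(x,v)\le\rho\}$. A *$p$-sample* is the set obtained from $p$ independent uniform draws of a vertex.

**Lemma 5.** Fix a family $\mathcal F$ of vertex sets, and draw a $p$-sample $P$. W.h.p., every member of $\mathcal F$ disjoint from $P$ has size $O((n/p)\log(n|\mathcal F|))$.

*Proof.* A set $Z$ is missed with probability at most $e^{-p|Z|/n}$. Take a union bound. ∎

A relation $\to$ is *total* if $x\to y$ or $y\to x$ for all $x,y$, including $x=y$.

**Lemma 6.** Let $\to$ be total on a set $Q$ with $|Q|\le n$. There is a set $R\subseteq Q$ of size $O(\log n)$ such that every $x\in Q$ has some $v\in R$ with $v\to x$. Given constant-time access to the relation, $R$ can be found in time $\tilde O(|Q|)$ w.h.p.

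*Proof.* A random element points to at least half of $Q$ in expectation. So with probability at least $1/3$, it points to at least a quarter of $Q$. Find such an element by repeated trials and add it to $R$. Delete the elements it points to, and repeat. ∎

## 3. The diameter algorithm: proof of Theorem 1

Rescale so that $K=2r$, and put $p=\lceil n^{r/(3r-1)}\rceil$. We must accept if $D\le K$ and reject if $D>2K-1$, in time $\tilde O(np)$.

To *probe* $v$ is to compute all distances to and from $v$, and to reject if one exceeds $K$. Call $(s,t)$ *far* if $d(s,t)>2K-1$. If $(s,t)$ is far and $v$ was probed without rejection, the triangle inequality gives
$$d(s,v)>K-1\quad\text{and}\quad d(v,t)>K-1.\tag{1}$$

A set $X$ is a *source $j$-cover* if $d(u,X)\le j$ for every vertex $u$. A set $Y$ is a *target $j$-cover* if $d(Y,u)\le j$ for every vertex $u$.

**Lemma 7.** Let $0<j<K$. In time $\tilde O(n)$ we can either correctly reject, or find a source $j$-cover $X_j$ and a target $(K-j)$-cover $Y_{K-j}$. W.h.p., $|X_j||Y_{K-j}|=O(n\log n)$.

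*Proof.* Let $P_{-1}=\emptyset$ and $P_{\lceil\log_2n\rceil}=V$. For the indices in between, let $P_i$ be a $2^i$-sample. Using multi-source Dijkstra, find the first $P_i$ that is a source $j$-cover, and set $X_j=P_i$.

Some vertex $v$ has $d(v,P_{i-1})>j$. By Lemma 5, its ball $B=B^+(v,j)$ has size $O(n\log n/2^i)$; this is trivial if $i=0$. Probe $v$. Let $Y_{K-j}$ consist of $B$ and its out-neighbors, so that $|Y_{K-j}|\le3|B|$.

For $u\notin B$, a shortest path from $v$ to $u$ has length at most $K$. Its first vertex $y$ outside $B$ lies in $Y_{K-j}$ and has $d(v,y)>j$. Hence $d(y,u)<K-j$. ∎

**Step 1: build covers.** Apply Lemma 7 for $j=1,3,\dots,K-1$. Since $K$ is even, this gives $X_j$ and $Y_j$ for every odd $j<K$. If one of these sets has at most $p$ vertices, probe all of its vertices, and accept unless a probe rejects. By (1), acceptance implies that there is no far pair. From now on, assume all these sets have more than $p$ vertices.

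**Step 2: choose two covers.** There are $r-1$ pairs $(\sigma,\tau)$ of positive odd integers with $\sigma+\tau=K-2$. The corresponding pairs $(X_\sigma,Y_\tau)$ use each cover once, except $X_{K-1}$ and $Y_{K-1}$. Since $n^r\le p^{3r-1}$,
$$\prod_{(\sigma,\tau)}|X_\sigma||Y_\tau|\le\frac{O(n\log n)^r}{p^2}\le O(\log n)^r\,p^{3(r-1)}.$$
So we can choose a pair $X=X_\sigma$, $Y=Y_\tau$ with
$$|X||Y|=O(p^3\log^2n).\tag{2}$$
Both sets have more than $p$ vertices, so both have size $\tilde O(p^2)$.

**Step 3: reduce overlaps.** For $x\in X$ let $B_x=B^+(x,\tau+1)$. For $y\in Y$ let $B'_y=B^-(y,\sigma+1)$. A ball and its center are *live* as long as the ball contains no probed vertex.

Probe a fresh $p$-sample. By Lemma 5, every live ball now has size $\tilde O(n/p)$. Compute all live balls, with their distances, in time $(|X|+|Y|)\,\tilde O(n/p)=\tilde O(np)$.

While some vertex lies in more than $|X|/p$ live balls $B_x$, or in more than $|Y|/p$ live balls $B'_y$, probe it. Each probe kills those balls, so there are at most $2p$ such probes. Maintaining the counts takes time linear in the total size of the balls.

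**Step 4: check the live pairs.** Consider each edge $(w,w')$, with weight $c$, and also each pair $w=w'$, with $c=0$. For every live $x$ with $w\in B_x$ and every live $y$ with $w'\in B'_y$, mark $(x,y)$ if
$$d(x,w)+c+d(w',y)\le K.$$
Accept if and only if all live pairs in $X\times Y$ are marked.

By Step 3 and (2), the enumeration takes time $O(n\cdot|X||Y|/p^2)=\tilde O(np)$. The table of marks has size $\tilde O(p^3)\le\tilde O(np)$.

**Correctness.** We claim that a live pair is marked exactly when $d(x,y)\le K$. A mark certainly implies this inequality. Conversely, take a shortest path of length at most $K$, and let $w$ be its last vertex in $B_x$. If $w=y$, use $w'=w$. Otherwise, the next vertex $w'$ has $d(x,w')>\tau+1$, so $d(w',y)<K-\tau-1=\sigma+1$. In both cases the pair is marked. Thus the tester accepts when $D\le K$.

Now suppose $(s,t)$ is far and no probe rejects. Choose $x\in X$ with $d(s,x)\le\sigma$, and $y\in Y$ with $d(y,t)\le\tau$. Then $B_x\subseteq B^+(s,K-1)$ and $B'_y\subseteq B^-(t,K-1)$. By (1), both balls are live. But
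$$d(x,y)\ge d(s,t)-\sigma-\tau>K,$$
so $(x,y)$ is unmarked and the tester rejects.

The ratio is $(2K-1)/K=2-\frac1{2r}$, and $np=O(m^{4/3+1/(9r-3)})$. ∎

## 4. The lower bound: proof of Theorem 2

Assume $V_1\ne\emptyset$. Split each vertex of $V_1$ into a source, which keeps its outgoing edges, and a sink, which keeps its incoming edges. The result is a DAG $H$ of size $O(N)$ whose paths have at most $k$ edges.

Let $q=\max\{2,\lceil\sqrt N\rceil\}$ and $I=[q]\times[q]$. List all the source–sink pairs as $(u_i,v_i)$ for $i\in I$, with repetitions if necessary. Call $i$ *bad* if $u_i$ does not reach $v_i$. We have a yes-instance exactly when no index is bad.

One copy of $H$ per index would have total size $N^2$. The following gadget uses only one copy per row and per column of $I$.

### 4.1 The switch

A *point* is a singleton subset of $I$, and a *line* is a row or a column. A *label* is a point or a line. The *switch* $\Gamma$ is the disjoint union of:

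- a copy $H_A$ of $H$ for each line $A$;
- a single vertex $z_{A,B}$ for each ordered pair of disjoint lines $A,B$.

It has size $O(N^{3/2})$. Give each vertex two lines. For $x\in H_A$, put $\alpha(x)=\beta(x)=A$. For $x=z_{A,B}$, put $\alpha(x)=A$ and $\beta(x)=B$.

For labels $\lambda,\mu$, define sets of entrances and exits:
$$\mathrm{Ent}(\lambda)=\{z_{A,B}:\lambda\subseteq A\}\cup\{u_i\text{ in }H_A:\lambda\cap A=\{i\}\},$$
$$\mathrm{Ex}(\mu)=\{z_{A,B}:\mu\subseteq B\}\cup\{v_i\text{ in }H_A:\mu\cap A=\{i\}\}.$$
Each set has at most $2q$ vertices. If $\lambda$ is a point, then
$$\lambda\subseteq\alpha(x)\ \text{ for }x\in\mathrm{Ent}(\lambda),\qquad\lambda\subseteq\beta(x)\ \text{ for }x\in\mathrm{Ex}(\lambda).\tag{3}$$

**Lemma 8.** Let $\lambda,\mu$ be labels, at least one of them a point. Then $\Gamma$ has a path, possibly of length zero, from $\mathrm{Ent}(\lambda)$ to $\mathrm{Ex}(\mu)$ if and only if $\lambda\cap\mu$ contains no bad index.

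*Proof.* Suppose $\lambda\cap\mu=\emptyset$. Then there are disjoint lines $A\supseteq\lambda$ and $B\supseteq\mu$. Indeed, two distinct points differ in row or column, and a point outside a line lies on a parallel line. The vertex $z_{A,B}$ is the required path.

Suppose $\lambda\cap\mu=\{i\}$ and $i$ is not bad. At most one of the labels is a line, so some line $A$ through $i$ has $\lambda\cap A=\mu\cap A=\{i\}$. Use the path from $u_i$ to $v_i$ in $H_A$.

Finally, suppose $i\in\lambda\cap\mu$ is bad. A path consisting of $z_{A,B}$ would give $i\in A\cap B$, which is impossible. A path in $H_A$ goes from $u_j$ to $v_{j'}$, where $\lambda\cap A=\{j\}$ and $\mu\cap A=\{j'\}$. One of the labels is $\{i\}$, so $i\in A$. Hence $j=j'=i$, contradicting that $i$ is bad. ∎

### 4.2 The graph

In a yes-instance, *all* pairs of vertices must be close, including vertices inside gadgets. We arrange this by attaching every vertex to a system of ports.

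**Ports.** The labels of *level* $\sigma$ are the points if $0\le\sigma<L$, and the lines if $L\le\sigma<2L$. For each level $\sigma$ and each label $\lambda$ of that level, create an *out-port* $\mathrm{out}(\lambda,\sigma)$ and an *in-port* $\mathrm{in}(\lambda,\sigma)$. Add one *hub*, regarded as both an out-port and an in-port, with level $2L$ and label $I$.

**Bridges.** For each pair $\sigma,\tau\ge0$ with $\sigma+\tau<2L$, create a *bridge* consisting of:

- a fresh copy of $\Gamma$;
- an *entry path* of $L$ edges from $\mathrm{out}(\lambda,\sigma)$ to $x$, for each label $\lambda$ of level $\sigma$ and each $x\in\mathrm{Ent}(\lambda)$;
- an *exit path* of $L$ edges from $x$ to $\mathrm{in}(\mu,\tau)$, for each label $\mu$ of level $\tau$ and each $x\in\mathrm{Ex}(\mu)$.

The paths have fresh interior vertices. Since $\min(\sigma,\tau)<L$, Lemma 8 applies to every out-port and in-port of a bridge.

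Vertices other than ports are *inner*. Each inner vertex has a *position* $\pi$. Positions run through $1,\dots,L-1$ along entry paths, equal $L$ throughout $\Gamma$, and run through $L+1,\dots,2L-1$ along exit paths.

**Levels and labels of vertices.** Each vertex $y$ has a source level $a(y)$ and a target level $b(y)$:

| Vertex $y$ | $a(y)$ | $b(y)$ |
|---|---|---|
| out-port of level $\sigma$ | $\sigma$ | $2L$ |
| in-port of level $\tau$ | $2L$ | $\tau$ |
| position $\pi$ in bridge $(\sigma,\tau)$ | $\min(\sigma+\pi,2L)$ | $\min(\tau+2L-\pi,2L)$ |

If $a(y)=2L$, put $\mathrm{src}(y)=I$. Otherwise:

- $\mathrm{src}(y)=\lambda$ if $y$ is $\mathrm{out}(\lambda,\sigma)$ or is interior to an entry path from it;
- $\mathrm{src}(y)=\alpha(x)$ if $y$ is a switch vertex $x$ or is interior to an exit path from $x$.

Symmetrically, if $b(y)=2L$, put $\mathrm{tgt}(y)=I$. Otherwise:

- $\mathrm{tgt}(y)=\mu$ if $y$ is $\mathrm{in}(\mu,\tau)$ or is interior to an exit path to it;
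- $\mathrm{tgt}(y)=\beta(x)$ if $y$ is a switch vertex $x$ or is interior to an entry path to $x$.

**Links.** For each vertex $y$ other than the hub, add two edges:

1. Add an edge from $y$ to one out-port whose label contains $\mathrm{src}(y)$. Use level $a(y)+1$ if $y$ is an out-port, and level $a(y)$ otherwise.
2. Add an edge to $y$ from one in-port whose label contains $\mathrm{tgt}(y)$. Use level $b(y)+1$ if $y$ is an in-port, and level $b(y)$ otherwise.

Such ports exist. The set $\mathrm{src}(y)$ is a point when $a(y)<L$, and is contained in a line when $a(y)<2L$. The same holds for $\mathrm{tgt}(y)$ and $b(y)$.

There are $O(L^2)$ bridges, each of size $O(N^{3/2}+Lq^3)$. So the size and construction time are $O(L^3N^{3/2})$.

### 4.3 Yes-instances

Let $x,y$ be any vertices. In at most one step, $x$ reaches an out-port of level $a(x)$. In at most one step, $y$ is reached from an in-port of level $b(y)$.

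If $a(x)+b(y)\ge2L$, links join these ports through the hub in $(2L-a(x))+(2L-b(y))\le2L$ steps. Otherwise, bridge $(a(x),b(y))$ exists. By Lemma 8, it joins the ports in at most $2L+k$ steps. Hence the diameter is at most $2L+k+2$.

### 4.4 No-instances

**Lemma 9.** Every edge $(x,y)$ satisfies:

1. $a(y)\le a(x)+1$, and if $a(x)<2L$, then $\mathrm{src}(x)\subseteq\mathrm{src}(y)$.
2. $b(x)\le b(y)+1$, and if $b(y)<2L$, then $\mathrm{tgt}(y)\subseteq\mathrm{tgt}(x)$.

*Proof.* By symmetry, it suffices to prove the first statement. It is trivial if $a(x)=2L$, which covers links of the second kind. It holds by definition for links of the first kind.

Along a bridge edge, the source level increases by at most one. If $a(y)=2L$, the inclusion is trivial. Otherwise, $\mathrm{src}$ can change only on the last edge of an entry path. There $\sigma+L=a(y)<2L$, so the label of the entry port is a point. Now (3) gives the inclusion. ∎

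Let $i$ be bad, and put $s=\mathrm{out}(\{i\},0)$ and $t=\mathrm{in}(\{i\},0)$. Suppose there is a path $s=x_0,\dots,x_\ell=t$ with $\ell\le4L-2$.

Lemma 9 gives $a(x_j)\le j$ and $b(x_j)\le\ell-j$. In particular, $\ell\ge2L$. Put $c=2L-1$. Applying Lemma 9 along the path shows:

- For $j\le c$, we have $a(x_j)<2L$ and $i\in\mathrm{src}(x_j)$. So $x_j$ is not an in-port.
- For $j\ge c$, we have $b(x_j)<2L$ and $i\in\mathrm{tgt}(x_j)$. So $x_j$ is not an out-port.

Thus the path avoids the hub, and $x_c$ is inner. Consider the maximal run of inner vertices containing $x_c$. It is preceded by some $\mathrm{out}(\lambda,\sigma)$ with $i\in\lambda$, and followed by some $\mathrm{in}(\mu,\tau)$ with $i\in\mu$.

Every link ends at an out-port or starts at an in-port. So the segment between these two ports uses no links. It therefore crosses a single bridge, passing from $\mathrm{Ent}(\lambda)$ to $\mathrm{Ex}(\mu)$. This contradicts Lemma 8. Hence $d(s,t)\ge4L-1$. ∎

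## 5. Min-diameter: proof of Theorem 3

Rescale so that $K=1$, and write $x\to y$ if $d(x,y)\le1$. Put $J=\lceil1/\varepsilon\rceil$. We may assume $J\le n$, since otherwise there is time to compute all distances.

Draw a $\lceil\sqrt n\rceil$-sample $P$ of *pivots*, and compute all distances to and from them. Reject if some pivot is at min-distance greater than 1 from some vertex.

**Step 1: reduce to small classes.** If $u\to v\to u$ for some pivot $v$, then $u$ has min-distance at most 2 to every vertex. Discard every such $u$ as a candidate endpoint, while keeping it in the graph.

Group the remaining vertices into classes according to the set $\{v\in P:u\to v\}$. If $u,u'$ lie in different classes, then without loss of generality $u\to v$ and $u'\not\to v$ for some pivot $v$. Hence $v\to u'$ and $d(u,u')\le2$. So only pairs within a class need checking.

We claim that if $D\le1$, then w.h.p. each class has size $\tilde O(\sqrt n)$. For $s,t$ in one class, the set $\{x:s\to x\to t\}$ contains no pivot. Indeed, such a pivot $v$ would also satisfy $t\to v$, so $t$ would have been discarded. By Lemma 5, all these sets have size at most $z=O(\sqrt n\log n)$.

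When $D\le1$, the relation $\to$ is total. Every three vertices can therefore be ordered as $s\to x\to t$. A class of size $c$ thus satisfies $\binom c3\le c(c-1)z$, which gives $c\le6z+2$.

**Step 2: run a pruned search from each $s$.** For $j=1,\dots,J$, apply Lemma 6 to $P\cap B^+(s,j/J)$, obtaining a set $R_j$. Then
$$Z_j=\{x\in B^+(s,j/J):\text{no }v\in R_j\text{ has }v\to x\}$$
contains no pivot. This set is determined by $s$, $j$ and $O(\log n)$ further vertices. It therefore belongs to a family of $n^{O(\log n)}$ sets fixed before sampling. By Lemma 5, $|Z_j|=\tilde O(\sqrt n)$.

Run Dijkstra from $s$, stopping when the keys exceed 1. When $x$ is extracted with key $\delta(x)$, let $j\ge1$ be least with $\delta(x)\le j/J$. Relax the edges leaving $x$ only if no $v\in R_j$ has $v\to x$. Since $d(s,x)\le\delta(x)$, every expanded vertex lies in some $Z_j$. The search therefore takes time $\tilde O(J\sqrt n)$.

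For each $t$ in the class of $s$, compute
$$e(s,t)=\min\Big\{\delta(t),\ \min_{v\in R_1\cup\dots\cup R_J}\big(d(s,v)+d(v,t)\big)\Big\},$$
where $\delta(t)=\infty$ if $t$ was not reached. Always $e(s,t)\ge d(s,t)$.

Suppose $d(s,t)\le1$, and fix a shortest path. Its vertices are extracted with their exact distances, up to and including the first one that is not expanded. If all are expanded, then $\delta(t)=d(s,t)$. Otherwise, let $x$ be the first unexpanded vertex. Some $v\in R_j$ has $d(v,x)\le1$ and $d(s,v)\le j/J\le d(s,x)+\varepsilon$. Hence
$$e(s,t)\le d(s,x)+\varepsilon+1+d(x,t)\le2+\varepsilon.$$

Accept if and only if $\min\{e(s,t),e(t,s)\}\le2+\varepsilon$ for all pairs within a class. This is a $(2+\varepsilon)$-tester with running time $\tilde O(Jn^{3/2})$. ∎

## 6. Directed 2-mode diameter: proof of Theorem 4

### 6.1 The algorithm

Rescale so that $K=1$. Write $x\to_r y$ if the red distance is at most 1, and $x\to_b y$ if the blue distance is at most 1. Define
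$$x\Rightarrow y\quad\text{if}\quad x\to_r y\ \text{ or }\ y\to_b x.$$

To *probe* $v$ is now to compute distances to and from $v$ in both colors, and to reject if a 2-mode distance exceeds 1. Assume below that no probe rejects. Then $\Rightarrow$ is total on the probed vertices.

Call $(s,t)$ *certified* if $s\to_c u\to_c v\to_c t$ for some color $c$ and some probed $u,v$, possibly equal. A certified pair has 2-mode distance at most 3.

**Lemma 10.** If $(s,t)$ is uncertified, each probed vertex $v$ has exactly one of two types:

- *late*: $s\to v$ holds only in red, and $v\to t$ holds only in blue;
- *early*: $s\to v$ holds only in blue, and $v\to t$ holds only in red.

If $v$ is late, $u$ is probed, and $v\Rightarrow u$, then $u$ is late.

*Proof.* Each of $s\to v$ and $v\to t$ holds in some color, and they have no color in common. This gives the two types. Suppose $v$ is late and $u$ is early. If $v\to_r u$, then $s\to_r v\to_r u\to_r t$. If $u\to_b v$, then $s\to_b u\to_b v\to_b t$. Either would certify the pair. ∎

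**Initial probes.** Let $p=\lceil n^{3/4}\rceil$.

1. Probe a $p$-sample $P$. Order it as $u_1\Rightarrow u_2\Rightarrow\dots\Rightarrow u_{|P|}$. Every total relation has such an ordering, found by insertion in quadratic time.
2. For every vertex $y$, let $\mathrm{lo}(y)$ be the least $i$ with $y\Rightarrow u_i$, or $\infty$ if there is none. For each $j$, find $x,y$ with $u_j\Rightarrow x\Rightarrow y$ minimizing $\mathrm{lo}(y)$, and probe both. Finding them takes two multi-source searches from $\{x:u_j\Rightarrow x\}$.
3. Probe a fresh $p$-sample $P'$.

Let $Q$ be the set of the $O(p)$ vertices probed so far. Call a pair *open* if it is uncertified at this moment.

**Cells.** Call $A\subseteq Q$ *closed* if $v\in A$, $u\in Q$ and $v\Rightarrow u$ imply $u\in A$. For closed $A$, let $S_A$ consist of the vertices $s$ for which $s\to v$ holds only in red for $v\in A$, and only in blue for $v\in Q\setminus A$. Let $T_A$ consist of the vertices $t$ for which $v\to t$ holds only in blue for $v\in A$, and only in red for $v\in Q\setminus A$.

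By Lemma 10, every open pair lies in some *cell* $S_A\times T_A$. Conversely, every pair in a cell is open, because a certificate would violate closedness.

The sets $S_A$ are pairwise disjoint, as are the sets $T_A$. Closed sets are suffixes of an ordering of $Q$ as in step 1. So all the sets $S_A,T_A$ can be found in time $O(np)$.

Fix a nonempty cell. Then $A\cap P=\{u_j:j>c\}$ for some $c$. Define
$$E_c=\{x:x\Rightarrow u_j\text{ for some }j\le c\},\qquad F_c=\{x:u_j\Rightarrow x\text{ for some }j>c\}.$$
For any uncertified pair of the cell, Lemma 10 shows that probed vertices in $E_c$ are early, and probed vertices in $F_c$ are late. Moreover,
$$\text{there are no }x\in F_c\text{ and }y\in E_c\text{ with }x\Rightarrow y.\tag{4}$$
Otherwise, for some $j>c$, step 2 probed vertices $x',y'$ with $u_j\Rightarrow x'\Rightarrow y'\Rightarrow u_i$ and $i\le c$. This contradicts Lemma 10.

**Local searches.** For $s\in S_A$ and $t\in T_A$, define four Dijkstra searches of radius 1. Each may reach the indicated vertices, but does not expand them.

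| Search | Does not expand |
|---|---|
| red, forward from $s$ | $F_c$ |
| red, backward from $t$ | $E_c$ |
| blue, forward from $s$ | $E_c$ |
| blue, backward from $t$ | $F_c$ |

**Lemma 11.** W.h.p., every local search reaches $\tilde O(n/p)$ vertices.

*Proof.* First we bound $V\setminus(E_c\cup F_c)$. Apply Lemma 6 to the reversed relation on $\{u_j:j\le c\}$, obtaining $R$. Apply it to $\Rightarrow$ on $\{u_j:j>c\}$, obtaining $R'$. The set
$$\{x:\ x\not\Rightarrow v\text{ for all }v\in R,\ \text{ and }v\not\Rightarrow x\text{ for all }v\in R'\}$$
contains $V\setminus(E_c\cup F_c)$ and misses $P$. It is one of $n^{O(\log n)}$ sets fixed in advance, so it has size $\tilde O(n/p)$.

Every other vertex expanded by the first search lies in $\{x\in E_c:s\to_r x\}$. This set misses $P'$, because probed vertices in $E_c$ are early. It is one of polynomially many sets fixed before drawing $P'$, so it also has size $\tilde O(n/p)$. The other three searches are symmetric, and degrees are bounded. ∎

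**Lemma 12.** Let $(s,t)$ lie in the cell. If $s\to_r t$, the two red searches meet at a vertex $w\in F_c\cup\{t\}$, with total distance at most 1. If $s\to_b t$, the same holds for the blue searches, with $w\in E_c\cup\{t\}$.

*Proof.* On a shortest red path, let $w$ be the first vertex in $F_c$, or $t$ if there is none. The forward search can follow the path to $w$. Every later vertex $y$ has $w\Rightarrow y$, so $y\notin E_c$ by (4). Thus the backward search can follow the rest of the path.

For blue, take the first vertex $w$ in $E_c$, or $t$ if there is none. Every later vertex $y$ has $y\Rightarrow w$, so $y\notin F_c$ by (4). ∎

**Checking a cell.** If $|S_A||T_A|\le n$, run the four searches for every pair in the cell. Reject if, for some pair, they find no path of length at most 1. By Lemma 12, such a rejection is correct.

If $|S_A||T_A|>n$, choose one $s_0\in S_A$. Probe every vertex reached by its two forward searches, including $s_0$ itself. We claim that this certifies the whole cell.

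Suppose $(s,t)$ in the cell remains uncertified. Since $s_0$ was probed, $s_0\to t$ holds in some color, say red. Lemma 12 gives a probed vertex $w\in F_c\cup\{t\}$ with $w\to_r t$. If $w\in F_c$, then $w$ is late, contradicting $w\to_r t$. If $w=t$, then $w\to t$ holds in both colors, contradicting Lemma 10. The blue case is symmetric.

Accept if nothing has rejected. In that case, every pair has 2-mode distance at most 3. If $D\le1$, no probe or cell check rejects.

Finally, disjointness and Cauchy–Schwarz give
$$\sum_A\min\{|S_A||T_A|,n\}\le\sqrt n\sum_A\sqrt{|S_A||T_A|}\le n^{3/2}.$$
The total time is therefore $\tilde O(np+n^{3/2}\cdot n/p)=\tilde O(m^{7/4})$.

### 6.2 The lower bound

We use the switch of Section 4.1. Create vertices $\mathrm{out}(\lambda)$ and $\mathrm{in}(\lambda)$ for every label. Take three copies $\Gamma_1,\Gamma_2,\Gamma_3$ of the switch. They serve pairs $(\lambda,\mu)$ of types (point, point), (point, line) and (line, point), respectively. Add these red edges:

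- In each copy, add edges from $\mathrm{out}(\lambda)$ to $\mathrm{Ent}(\lambda)$, and from $\mathrm{Ex}(\mu)$ to $\mathrm{in}(\mu)$, for labels of the appropriate types.
- For $x\in\Gamma_1\cup\Gamma_2$, add an edge from $x$ to $\mathrm{out}(\alpha(x))$.
- For $x\in\Gamma_3$, add an edge from $\mathrm{in}(\beta(x))$ to $x$.
- For all lines $A,B$, add an edge from $\mathrm{out}(A)$ to $\mathrm{in}(B)$.

Three kinds of edges are *heavy*, with weight $M$: those leaving $\mathrm{out}(\lambda)$ for a point $\lambda$, those leaving $\Gamma_3$, and those in the last item. All other edges have weight 1.

Let $S$ consist of the out-vertices, $\Gamma_1$ and $\Gamma_2$. Let $T$ consist of the remaining vertices. In blue, put a bidirected unit-weight star on each of $S$ and $T$. Add a unit-weight blue edge from the center of $T$ to the center of $S$. Blue distances are then infinite from $S$ to $T$, and at most 3 otherwise. The total size is $O(N^{3/2})$.

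In a yes-instance, every out-vertex reaches every in-vertex within red distance $M+k+1$, by Lemma 8 and the direct edges between lines. So the 2-mode diameter is at most $M+k+3$.

Now let $i$ be bad, and consider a red path from $\mathrm{out}(\{i\})$ to $t=\mathrm{in}(\{i\})$. Its first edge is heavy. By (3), it enters a part of $\Gamma_1$ or $\Gamma_2$ whose $\alpha$-line $A$ contains $i$.

Suppose it leaves that copy for some $\mathrm{in}(\mu)$. Lemma 8 gives $i\notin\mu$. By (3), $\mathrm{in}(\mu)$ can reach $\mathrm{in}(\{j\})$ only when $j\in\mu$, so it cannot reach $t$.

The path must therefore go to $\mathrm{out}(A)$. By Lemma 8, it cannot reach $t$ by entering $\Gamma_3$ directly from there. So it takes a second heavy edge to some $\mathrm{in}(B)$, and later a third heavy edge to leave $\Gamma_3$. The 2-mode diameter is at least $3M$.

Taking $M$ to be a sufficiently large constant, any fixed ratio below 3 in time $O(m^c)$ solves All-Nodes $k$-Cycle in time $O(N^{3c/2})$. ∎
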